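\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\wh}{\widehat}
\newcommand{\Mor}{{\rm Mor}}
\newcommand{\Map}{{\rm Map}}
\newcommand{\Bad}{{\rm Bad}}
\newcommand{\Thin}{{\rm Thin}}
\newcommand{\Conf}{{\rm Conf}}
\newcommand{\codim}{{\rm codim}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\RHom}{{\rm RHom}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Conj}[Thm]{Conjecture}
\newtheorem{Pro}[Thm]{Problem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\begin{document}

\title{The Homology of Spaces of Rational Curves on General Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\mb{P}^n$ be a general complex hypersurface of degree $3\leq d\leq n-1$. We show that the space of degree $e$ maps $\mb{P}^1\to X$ that are based at a very general point and do not cover a line has the integral homology of the double loop space of $X$, in a range growing linearly with $e$. This is the homological Cohen--Jones--Segal conjecture for these hypersurfaces. The main case is $d=n-1$, where covers of lines form extra components and the statement is false unless they are removed. Along the way, we prove that the evaluation map of the Kontsevich space is flat in every degree when $d=n-1$.
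\end{abstract}

\maketitle

\section{Introduction}
There are two standard predictions about the space of rational curves of large degree on a general Fano hypersurface. Deformation theory predicts its dimension, and comparison with continuous maps predicts its homology. In this paper we confirm the second prediction for hypersurfaces of degree at most $n-1$ in $\mb{P}^n$.

\subsection{Problem statement}
The starting point is a conjecture of Coskun, Harris, and Starr.

\begin{Conj}[{\cite{CS}}]\label{CHS}
Let $X\subset\mb{P}^n$ be a general hypersurface of degree $d\leq n$ and dimension at least $3$. The space of smooth rational curves of degree $e$ on $X$ is irreducible of the expected dimension. If $d\leq n-1$, then $\Mbar_{0,1}(X,e)\to X$ is flat.
\end{Conj}

Riedl and Yang \cite{RY} proved this for $d\leq n-2$. The case $d=n-1$ motivated Tseng's study of hypersurfaces with too many lines through a point \cite{T}.

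Irreducibility is the degree zero part of a much stronger expectation, which goes back to Segal \cite{Segal} and to Cohen, Jones, and Segal \cite{CJS}. For $y\in X$, let $\Mor_{e,y}$ be the space of degree $e$ maps $f:\mb{P}^1\to X$ with $f(\infty)=y$. Let $\Omega^2_eX$ be the corresponding space of continuous maps. Its homotopy type does not depend on $e$.

\begin{Pro}\label{CJSP}
Does the inclusion $\Mor_{e,y}\to\Omega^2_eX$ induce an isomorphism on $H_i$ once $e$ is large compared to $i$?
\end{Pro}

For $d=n-1$ the answer is no, already for $i=0$. There are $d!$ lines through a general point, and the covers of each form a connected component of $\Mor_{e,y}$. In the language of Manin's conjecture, they are an accumulating thin set \cite{LT}. The real question in this case is whether the remaining curves have the predicted homology.

\subsection{Results and applications}
Throughout, $X\subset\mb{P}^n_{\mb{C}}$ is a general hypersurface of degree $3\leq d\leq n-1$, and $C$ is a constant depending only on $n$. A single Zariski open set of hypersurfaces works for all $e$.

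\begin{Thm}\label{MAIN}
Let $y\in X$ be very general, and let $\Mor'_{e,y}\subset\Mor_{e,y}$ consist of the maps whose image is not a line. If $e\geq C(i+1)$, then inclusion induces an isomorphism
\[
H_i(\Mor'_{e,y};\mb{Z})\cong H_i(\Omega^2_eX;\mb{Z}).
\]
\end{Thm}

For example, $\Omega^2_eX$ is equivalent to the double loop space of the link of the cone over $X$, and this link is $(n-2)$-connected. So for large $e$, the reduced homology of $\Mor'_{e,y}$ vanishes below degree $n-3$. In degree $n-3$ its rank is the primitive middle Betti number of $X$.

There is also a version for an arbitrary base point, or for none. In the spirit of Peyre \cite{Peyre}, it keeps only the sufficiently free curves. Call $f$ \emph{$\mu$-free} if every summand of $f^*T_X$ has degree at least $\mu$. Write $\Mor_e$ for the space of all degree $e$ maps $\mb{P}^1\to X$, and use a superscript $\mu$ for $\mu$-free loci.

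\begin{Thm}\label{FREE}
Suppose $\mu\geq i+4$ and $e\geq C\mu$. For every $y\in X$, the inclusions
\[
\Mor^\mu_{e,y}\to\Omega^2_eX\qquad\text{and}\qquad\Mor^\mu_e\to\Map_e(S^2,X)
\]
induce isomorphisms on $H_i(-;\mb{Z})$.
\end{Thm}

The proofs need the flatness statement of Conjecture \ref{CHS}, so we first complete its proof.

\begin{Thm}\label{FLAT}
For all $e\geq1$, every fiber of $\Mbar_{0,1}(X,e)\to X$ has pure dimension $(n+1-d)e-2$.
\end{Thm}

We do not treat $d=n$. There Theorem \ref{FLAT} is false, and our argument uses it in an essential way.

\subsection{Previous work}
Theorem \ref{FLAT} is known for $d\leq n-2$ by \cite{RY}, following \cite{HRS,BK}. For $d=n-1$, Tseng \cite{T2} used the results of \cite{T} to prove it for $e$ up to roughly $\frac{2-\sqrt2}{2}n$. We use both results.

Problem \ref{CJSP} has a positive answer for projective space \cite{Segal} and for many varieties with a large group action \cite{BHM}. Results for some del Pezzo surfaces were obtained more recently; see \cite{DT} and the survey \cite{Tan}. For hypersurfaces, Browning and Sawin \cite{BS} studied the stable cohomology of a closely related space by a geometric circle method, with $n$ exponentially large in $d$.

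The recent preprint \cite{Stab} shows that, for a rationally connected variety, the space of based holomorphic spheres becomes equivalent to the double loop space after passing to a limit under gluing of a very free sphere. A statement about the limit does not determine the homology in any one degree $e$, as the covers of lines illustrate. We do not use it.

\subsection{Proof idea}
We allow the polynomials defining a map to have common zeros. The resulting space of quasimaps is a cone cut out by few equations, so the Lefschetz theorem computes its cohomology in low degrees. We then have to remove two loci: the curves that are not sufficiently free, and the curves with base points. When $d=n-1$, the first locus has codimension $0$ and the second has codimension $1$.

For the first locus, we show that the cohomology of its complement is unchanged by adding a base point. To see this, we require the values of the curve at many points to lie on a general complete intersection in a power of $X$. This preserves cohomology in low degrees and pushes the bad locus into high codimension. On the other hand, after adding many base points, the bad locus can locally be deformed off itself by smoothing combs, as in \cite{GHS}. Together these show that the bad locus contributes nothing.

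For the second locus, we first forbid base points at finitely many places, using a local model adapted from Drinfeld \cite{Dr}. We then let these places vary, using a simplicial resolution in the manner of Vassiliev \cite{Vas}. When $d=n-1$, dimension counts do not make this resolution converge. The missing cancellation comes from the monodromy of the lines through a point.

\section{Example}
Both difficulties can be seen on a cubic threefold $X$. This section is informal and is not used later.

Fix a general point $y\in X$ and a vector $\wh y$ over it. Let $Z_e$ be the set of polynomials $x(t)=\wh yt^e+\cdots$ with values in the cone over $X$. The homotopy $\lambda^ex(t/\lambda)$ contracts $Z_e$ to a point. There are six lines through $y$, so $Z_1$ consists of six planes. They are glued along the line of polynomials $(t-z)\wh y$ that have a base point. For larger $e$, each of the six lines gives a component $\mb{A}^{2e}$ of $Z_e$, and there is one more component of the same dimension. We want the homology of the base point free part of this last component. It meets each of the other six along a divisor.

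Now let $f$ be a free map and consider $(t-z)f(t)$. The base point can be resolved by growing any of the six lines through $f(z)$, so $Z_e$ has six branches there. Their difference classes form a local system $\rho$ of rank $5$ on an open subset of $X$. Summing over $z$ means taking the cohomology of $f^*\rho$. If $f$ covers a line, this has an $H^0$. If $f$ is sufficiently general, it does not, and we gain one cohomological degree from the base point.

\section{Setup}
Conventions:
\begin{enumerate}
\item $X=V(F)$, and $r=n+1-d\geq2$ is its index;
\item $\wh X\subset\mb{C}^{n+1}\setminus0$ is the punctured cone over $X$;
\item $a\gg b$ means $a\geq Cb$ for a sufficiently large $C$ depending only on $n$;
\item $\Lambda$ is an arbitrary field of coefficients, and complexes are bounded constructible complexes of $\Lambda$-sheaves in the analytic topology;
\item $t_z$ is a linear form on $\mb{P}^1$ vanishing at $z$, and $t$ denotes a local coordinate.
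\end{enumerate}
A map $f$ is $\mu$-free exactly when $H^0(f^*T_X)$ surjects onto the sections over a divisor of degree $\mu+1$. So evaluation at $\mu+1$ distinct points is smooth on the $\mu$-free maps. By generic smoothness, it is not dominant on any family of maps that are not $\mu$-free.

\subsection{Quasimaps}
\begin{Def}
Let $M_e$ be the space of nonzero $x\in H^0(\mb{P}^1,\mc{O}(e))^{n+1}$ with $F(x)=0$. Write $x=gf$, where $g$ is a binary form and $f$ has no zeros. We call the divisor of $g$ the \emph{base divisor} of $x$, and the map $f:\mb{P}^1\to X$ its \emph{handle}. Given $y\in X$, fix $\wh y\in\wh X$ over it, and let $Z_{e,y}\subset M_e$ be defined by $x(\infty)=\wh y$.
\end{Def}

The base point free locus of $Z_{e,y}$ is $\Mor_{e,y}$. We also use the \emph{graph space} of genus $0$ stable maps to $\mb{P}^1\times X$ of bidegree $(1,e)$. Such a map consists of the graph of a handle and of trees in the fibers, called \emph{bubbles}. Replacing each bubble of degree $k$ by a base point of multiplicity $k$ defines a proper morphism to $M_e/\mb{C}^*$.

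By Theorem \ref{FLAT}, a bubble of degree $k$ attached at a given point has $rk-2$ moduli. This gives the following dimension counts, which we use from Section \ref{SJ} on.
\begin{enumerate}
\item $\Mor_e$ has pure dimension $re+n-1$.
\item $M_e$ and $Z_{e,y}$ are complete intersections of pure dimensions $re+n$ and $re$. In either, the locus where the base divisor has degree $k$ and is supported at $s$ points has codimension $rk-s$.
\item The locus in the graph space with $s$ bubbles has dimension at most $re+n-1-s$. The same holds if we add marked points lying over prescribed distinct points of $\mb{P}^1$, since a bubble carrying a marked point gains one modulus and loses its position.
\end{enumerate}

\subsection{Depth}
We say that a complex $K$ on a variety has \emph{depth at least $a$} if $K\in{}^pD^{\geq a}$ for the middle perversity. Equivalently, for each $j$, the points whose costalk has nonzero $H^j$ form a set of dimension at most $j-a$. We use the following standard facts \cite{BBD,KS}.
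\begin{enumerate}
\item[(D1)] The constant sheaf on a local complete intersection of pure dimension $a$ has depth at least $a$. Depth bounds are preserved by $R\iota_*$ and $\iota^!$ for a locally closed embedding $\iota$. Smooth pullback raises depth by the relative dimension. Restriction to the zero locus of $s$ functions lowers it by at most $s$.
\item[(D2)] If $K$ has depth at least $a$ and $\iota$ is the inclusion of a locally closed set of dimension $b$, then $\iota^!K$ lies in degrees at least $a-b$.
\item[(D3)] If $K$ has depth at least $a$ on a projective variety, then restriction to a hyperplane section is an isomorphism on $H^j$ for $j<a-1$.
\item[(D4)] The cohomology of a $\mb{C}^*$-equivariant complex on a cone is its stalk at the vertex. So if such a complex on a punctured cone has depth at least $a$, restriction to the zero locus of $s$ homogeneous equations is an isomorphism on $H^j$ for $j<a-s-1$.
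\end{enumerate}

\section{Flatness}
In this section we prove Theorem \ref{FLAT}. By \cite{RY} we may assume $d=n-1$. The case $e=1$ is \cite[Theorem 2.1]{HRS}. Tseng \cite[Theorem 1.2]{T2} proves flatness for general $X$ in a range that includes all $e$ with $n\geq4e-2$.

\subsection{A minimal counterexample}
Let $e\geq2$ be the least degree in which the theorem fails, and let $W$ be a component of dimension at least $2e-1$ of the fiber over $p\in X$. By minimality, the maps in this fiber with reducible domain form a family of dimension at most $2e-3$. The boundary is a divisor, so $W$ contains no such map. Multiple covers form a family of dimension at most $2e-2$, so a general $f\in W$ is birational onto its image. Put the marked point at $0$.

By bend and break, the map from the universal curve over $W$ to $X$ has finite fibers away from the marked section. It is not dominant, since otherwise a general $f\in W$ would be free and $W$ would have the expected dimension. Hence $n\geq2e+2$. So only finitely many $e$ impose a condition on $X$, and it remains to rule out
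\[
e\geq3,\qquad 2e+2\leq n\leq4e-3.
\]
Suppose $W$ exists for general $X$. We may take $(F,p,W)$ to be a general member of an irreducible $PGL_{n+1}$-invariant family.

\subsection{Partitioning by span}
As in \cite{T}, we sort curves by their linear span. By \cite{GLP}, an integral curve of degree $e$ and arithmetic genus $\delta$ is $j$-normal for $j\geq e-2$, and imposes $de+1-\delta$ conditions on $F$. So an invariant family of such maps of codimension $\kappa$ in $\Mor_e(\mb{P}^1,\mb{P}^n)$ contributes a family of pointed curves of dimension at most $2e+n-3-(\kappa-\delta)$ to a general $X$. Any such family containing the general member of $W$ therefore satisfies
\begin{equation}\label{kappa}
\kappa-\delta\leq n-2.
\end{equation}
Maps spanning a $\mb{P}^{e-u}$ have $\kappa\geq u(n-e+u)$. Projecting to the plane from general points of the curve shows $\delta\leq u(u+1)/2$. Thus $\kappa-\delta\geq u(n-e)$, and \eqref{kappa} forces $u\leq1$. It follows that $\delta\leq1$ and $\kappa-\delta\geq2\delta$.

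Maps ramified at $0$ have $\kappa\geq n$, so they are also excluded. Finiteness of fibers gives $f^{-1}(p)=\{0\}$ for general $f\in W$. Hence the image of $f$ is smooth at $p$. Let $\mathfrak{c}\subset\mb{P}^1\setminus0$ be its conductor, of degree $2\delta$.

\subsection{Obstructions}
Since $W$ is too large, there is a nonzero functional $\alpha$ on $H^0(\mc{O}(de)(-0))$ with
\begin{equation}\label{obs}
\alpha(\xi\cdot\nabla F(f))=0\qquad\text{for all }\xi\in H^0(\mc{O}(e)(-0))^{n+1}.
\end{equation}
The forms $F$ occurring in our family with the given point $p$ have codimension at most $n-1$ among the forms vanishing at $p$. By generic smoothness, $f$ deforms along every tangent vector to this locus, so $\alpha\circ f^*$ annihilates the tangent space. As $f$ and $\alpha$ vary, the functionals $\alpha\circ f^*$ therefore span a space of dimension at most $n-1$. Choose a union $\Gamma$ of at most $n-1$ curves of $W$ whose functionals span it. Then every $\alpha\circ f^*$ kills the forms of degree $d$ vanishing on $\Gamma$.

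Containing $\Gamma$ imposes at most
\[
(4e-4)(4e-3)<\binom{2e+3}{4}
\]
conditions on quartic cones with vertex $p$. A variety of dimension $2e-1$ imposes at least $\binom{2e+3}{4}$ conditions on quartics. So the base locus in $\mb{P}^{n-1}$ of the cones containing $\Gamma$ has dimension at most $2e-2$. Only finitely many lines of $X$ pass through $p$, so their base locus in $X$ also has dimension at most $2e-2$. A general curve of $W$ therefore meets it only at $p$.

Two general such cones pull back to forms $G,G'$ with greatest common divisor $t^o$, where $4\leq o\leq4e$. Since $(d-8)e-2\delta+o\geq-1$, the Koszul complex gives
\[
(G,G')\cdot H^0(\mc{O}((d-4)e)(-\mathfrak{c}))=H^0(\mc{O}(de)(-\mathfrak{c}-o\cdot0)),
\]
and $\alpha$ kills this space. So $\alpha$ is the sum of a functional supported on $\mathfrak{c}$ and a differential operator at $0$ of some order $j\leq4e-1$. We have $j\geq1$, because $\xi\cdot\nabla F(f)$ takes arbitrary values on $\mathfrak{c}$.

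We now count the pairs $(f,\alpha)$ of this kind. For fixed $(f,\alpha)$, condition \eqref{obs} is linear on the forms $F$ containing the curve. We claim its rank is at least $(n-1)\min(j,e)$. Take cones $Q_1,\ldots,Q_{n-1}$ of degree $e$ over the curve that cut it out transversely at $p$. Consider $F=\sum P_aQ_a$, where each $f^*P_a$ vanishes on $\mathfrak{c}$. Since $(d-e)e\geq4e$, the $f^*P_a$ are arbitrary modulo $t^j$. Hence $\nabla F(f)$ vanishes on $\mathfrak{c}$ and is an arbitrary conormal vector modulo $t^j$. The operator at $0$ pairs these perfectly with the normal vectors $\xi/t$ modulo $t^j$, and $\xi/t$ is arbitrary modulo $t^e$. This proves the claim.

Up to scale, $\alpha$ depends on $j-1+2\delta$ parameters. Including \eqref{obs} in the count leading to \eqref{kappa} replaces its left side by at least
\[
(\kappa-\delta)-2\delta+(n-1)\min(j,e)-(j-1)\geq n-1,
\]
where we used $n\geq8$, $e\geq3$, and $j\leq4e-1$. This contradiction proves Theorem \ref{FLAT}. \qed

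\section{Curves that are not sufficiently free}\label{SJ}
\subsection{Lines through a point}
The lines through a general $y\in X$ form a smooth complete intersection $L_y$ of type $(2,\ldots,d)$ and dimension $r-2$ in $\mb{P}(T_yX)$. In particular their directions span $T_yX$, and $L_y$ is irreducible if $r\geq3$.

Suppose $r=2$. The universal line $U\to X$ is finite of degree $d!$. Let $X^\circ$ be the open set over which it is \'etale. A map $f:\mb{P}^1\to X$ meeting $X^\circ$ has a \emph{monodromy group} in $S_{d!}$, that of $f^*U$ over $f^{-1}(X^\circ)$. Loops persist under small deformations. So the monodromy group of any component of a limit is conjugate to a subgroup of that of the general member of a family.

\begin{Lem}\label{LINES}
Suppose $r=2$ and $\ell\subset X$ is a very general line. Then $[\ell]$ lies on no rational curve in the Fano scheme of $X$. The monodromy group of $\ell$ fixes one sheet and is transitive on the others.
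\end{Lem}

\begin{proof}
The Fano scheme is smooth with ample canonical bundle $\mc{O}(\binom{d+1}{2}-d-2)$, which gives the first claim.

For the second, fix $\ell$ and write $F=G_1+\cdots+G_d$. Here $G_j(y;v)$ is general of degree $d-j$ in the coordinates $y$ on $\ell$ and of degree $j$ in the remaining coordinates $v$. Let $T_0$ be the $n$-dimensional variety of lines $\ell'\neq\ell$ meeting $\ell$. We write $\ell'=\langle y,v+\tau u\rangle$, with $u$ a second point of $\ell$. The lines in $X$ are cut out by successive equations $E_1,\ldots,E_d$, where $E_j$ is $G_j(y;v)$ plus terms involving only $G_1,\ldots,G_{j-1}$. So each $T_j=V(E_1,\ldots,E_j)$ is a general member of a base point free system on $T_{j-1}$.

For $j<d$, this system has image of dimension at least $2$, because $\dim T_{j-1}\geq3$ and only $\tau$ can be forgotten. For $j=d$, the surface $T_{d-1}$ is generically finite over its image in the space of $v$. Indeed, $E_1$ leaves finitely many choices for $y$, and $E_2=G_2+\tau\,\partial_uG_1$ then generically determines $\tau$. By Bertini's theorem every $T_j$ is irreducible.
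\end{proof}

From now on, a \emph{very general} point of $X$ is one outside a fixed countable union of proper closed sets. We choose this union so that all rational curves through such a point are free and, if $r=2$, all lines through it satisfy Lemma \ref{LINES}.

\subsection{Breaking off a line}
\begin{Lem}\label{PEEL}
Let $e\gg c\geq1$, and let $B\subset\Mor_e$ be irreducible of codimension at most $c$. Let $V\subset\mb{P}^1\times X$ be the closure of the union of the graphs of its members. Suppose $V$ has a point lying over a very general point of $X$.

Then for very general $(z,y)\in V$, the fiber $V_z$ contains all the lines in some component of $L_y$. If $r=2$, the monodromy group of a general $f\in B$ contains that of a very general line.
\end{Lem}

The idea is to break off bubbles while keeping the handle large. A bubble with fewer moduli than expected lowers the codimension of the family of handles, and this can happen only $c$ times.

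\begin{proof}
Let $b=\dim B$. Choose general points $w_1,\ldots,w_N\in\mb{P}^1$ with $N>2e$. Take the closure of $B$ in the graph space with marked points over the $w_a$, and let $Y\subset X^N$ be its image. Evaluation is injective on $\Mor_e$, so $\dim Y=b$. Provided $b>(c+2)(n-1)$, the projection of $Y$ to the first $c+2$ factors has positive dimensional fibers. By the rigidity lemma, no complete curve in $\Mor_e$ has $f(w_1)$ constant. So the image of the boundary meets every curve in such a fiber. It follows that some boundary divisor maps onto a divisor in $Y$ that dominates the image of $Y$ in $X^{c+2}$.

Let the $w_a$ vary and forget the marked points. We obtain a boundary divisor $D$ in the closure of $B$ in the graph space. Suppose its general member has $s$ bubbles, of total degree $k$, and let $B'\subset\Mor_{e-k}$ be the family of handles. At most $s$ marked points lie on bubbles, so
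\[
b-1-s(n-1)\leq\dim B',\qquad b-1\leq\dim B'+rk-s.
\]
The second inequality says that $\codim B'\leq\codim B-(s-1)$, so $s\leq c+1$. Thus one of the first $c+2$ marked points lies on the handle, and $B'$ still sweeps out $V$.

Repeat with $B'$ in place of $B$ until the codimension fails to drop. The sum of the numbers $s$ is at most $2c+1$, so the total loss of dimension is at most $n(2c+1)$. Since $e\gg c$, each step is allowed. At the last step $s=1$ and $\dim D=\dim B'+rk-1$. So for very general $f\in B'$ and $z$, the bubbles attached at $y=f(z)$ fill a component of the fiber of $\Mbar_{0,1}(X,k)$ over $y$. This gives a component $Z'$ of $Z_{k,y}$ all of whose handles lie in $V_z$.

Now $Z_{k,y}$ is a complete intersection and a weighted cone, so it is connected in codimension one \cite{Har}. It is smooth at base point free maps, because $y$ is very general. If $r\geq3$, the base point locus has codimension at least $2$. Then $Z'=Z_{k,y}$, and every line through $y$ occurs as a handle.

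If $r=2$, then $Z_{k,y}$ is reducible, since the covers of each line give a component. So $Z'$ meets another component along a divisor in the base point locus. It therefore contains $t_wZ''$ for some $w$ and some component $Z''$ of $Z_{k-1,y}$. By induction on $k$, a line through $y$ occurs as a handle in $Z'$. This line was obtained from $B$ by successive specializations, which gives the statement on monodromy.
\end{proof}

\begin{Prop}\label{JUMP}
Let $e\gg c\geq1$, and let $B\subset\Mor_e$ be irreducible of codimension at most $c$. Suppose the curves of $B$ sweep out $X$ and are not all covers of lines. Then a general $f\in B$ is $c$-free. If $r=2$, its monodromy group is $2$-transitive.
\end{Prop}

\begin{proof}
If $r=2$, a very general $f\in B$ does not lift to $U$. Indeed, the induced map to the Fano scheme would be constant by Lemma \ref{LINES}, and $f$ would cover a line. So its monodromy group fixes no sheet, and Lemmas \ref{LINES} and \ref{PEEL} show that it is $2$-transitive.

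Suppose a general $f$ is not $c$-free. Let $j\leq c$ be the largest number of general points at which the evaluation $B\to X^j$ is dominant. Let $B'$ be the component of its fiber through a very general $f$. It has codimension at most $nc$, and the variety $V$ it sweeps out has $V_z\neq X$ for general $z$. Apply Lemma \ref{PEEL} to $B'$. We claim that $V_z$ contains every line through $y$, for very general $(z,y)\in V$. These lines span $T_yX$, so this is a contradiction.

The claim is clear for $r\geq3$. For $r=2$, the number of lines in $V_z$ through $y$ is constant on a dense open subset of $V$. It is not $1$, since then $f$ would lift to $U$. So if $\ell\subset V_z$ is a line through $y$, infinitely many other lines of $V_z$ meet $\ell$. By Lemma \ref{LINES}, all the lines through $y$ lie in $V_z$.
\end{proof}

\subsection{Two open sets}
\begin{Def}
Fix $c\geq1$. Let $\Bad_e\subset M_e$ be the closure of the set of quasimaps whose handle is not $c$-free, and let $M_e^\circ$ be its complement. For a proper closed $\Delta\subset X\times X$, let $\Thin(\Delta)\subset M_e$ be the closed set where the handle satisfies $f(\mb{P}^1)\times f(\mb{P}^1)\subset\Delta$.
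\end{Def}

\begin{Lem}\label{SHARP}
Let $e\gg c'\geq c$. There are a proper closed $\Delta\subset X\times X$ and a $\mb{C}^*$-invariant open set $M_e^\sharp\subset M_e^\circ$ with the following properties.
\begin{enumerate}
\item On $M_e^\sharp$, the base divisor has degree at most $c'$ and the handle is $4dc'$-free. If $r=2$, the handle has $2$-transitive monodromy.
\item $M_e\setminus M_e^\sharp$ is the union of $\Thin(\Delta)$ and a closed set of codimension greater than $c'$.
\end{enumerate}
Moreover, for any $e$ and $\Delta$, the set $\Thin(\Delta)\cap M_e^\circ$ has codimension at least $c/2$.
\end{Lem}

\begin{proof}
In each degree $e-k$ with $k\leq c'$, consider the locus of handles failing (1). By Proposition \ref{JUMP}, each of its components of codimension at most $c'$ consists of covers of lines or of curves in a proper subvariety. Choose $\Delta$ to contain all pairs of points on these curves. Then remove from $M_e$ the set $\Thin(\Delta)$ and the closure of the rest of the locus where (1) fails. For the last statement, evaluate at $\lfloor(c+1)/2\rfloor$ disjoint pairs of points.
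\end{proof}

\section{Local structure at base points}
\subsection{A product decomposition}
The following construction is adapted from \cite{Dr}. Fix $x_0\in M_e$ with handle $f$, a point $z$ at which $x_0$ vanishes to order $k\geq0$, and an integer $m\geq0$. Order the coordinates on $\mb{P}^n$ so that neither the first coordinate nor the last partial derivative $F_n$ vanishes at $f(z)$.

For $x$ near $x_0$, Weierstrass preparation writes $x$, on a small disc about $z$, uniquely as a unit times $(a,x',x_n)$ with $a$ monic of degree $k$. Let $q$ be the Weierstrass polynomial of $F_n(a,x',x_n)$, which has degree $(d-1)k$. Put $P=t^ma$ and divide with remainder:
\[
x'=\bar x'+Pq^3u,\qquad x_n=\bar x_n+Pq^2v.
\]
By Taylor expansion, $\bar x=(a,\bar x',\bar x_n)$ satisfies
\begin{equation}\label{model}
F_n(\bar x)\equiv0\pmod q,\qquad F(\bar x)\equiv0\pmod{Pq^3}.
\end{equation}
Let $\mc{D}_z$ be the finite type scheme of tuples $(a,q,\bar x',\bar x_n)$ satisfying \eqref{model}. We have defined a holomorphic map $\delta_z$ from a neighborhood of $x_0$ to $\mc{D}_z$.

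The point $\delta_z(x)$ depends only on the restriction of $x$ to the disc, up to a unit. It determines the base divisor in the disc, and it determines $x$ modulo $t^m$ up to a unit. On the locus where $x$ vanishes to order exactly $k$ at $z$, it is a regular function of the handle modulo $t^{m+3(d-1)k}$.

\begin{Lem}\label{PROD}
Let $S\subset\mb{P}^1$ be a finite set containing the base points of $x_0$, with multiplicities $k_z$, and choose $m_z\geq0$ for $z\in S$. Put
\[
\mc{T}=f^*T_X\Big(-\sum_{z\in S}(m_z+3(d-1)k_z)z\Big).
\]
If $H^1(\mc{T})=0$, then $\delta=(\delta_z)_{z\in S}$ is smooth at $x_0$.
\end{Lem}

\begin{proof}
We check the infinitesimal lifting criterion on $M_e/\mb{C}^*$. Suppose we are given a deformation of $x_0$ over an Artin ring, and a lift of its image under $\delta$ over a small extension. Away from $S$, the deformation lifts locally because $X$ is smooth. Near $z\in S$, \eqref{model} shows that $F(x)$ is divisible by $Pq^3$ for all $u$ and $v$. The derivative of $F(x)/Pq^3$ with respect to $v$ is the unit $F_n(x)/q$. So local lifts exist here too, and $u$ can be chosen freely.

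At $x_0$ we have $a=t^k$ and $q=t^{(d-1)k}$, and the entries of $x'/a$ are local coordinates on $X$. Hence the local lifts form a torsor under $\mc{T}$, and the obstruction to gluing them lies in $H^1(\mc{T})$.
\end{proof}

In particular, if $\sum m_z\leq c'$, then $M_e^\sharp$ is locally the product of the $\mc{D}_z$ and a manifold. Conditions imposed at different points of $\mb{P}^1$ involve different factors.

\subsection{Deforming away from the bad locus}
\begin{Lem}\label{GLUE}
Let $x_0\in M_e$ be arbitrary, and fix a finite set $S$ and integers $m_z$. There are a form $g$ with no zeros in $S$, a neighborhood $V$ of $x_0$, a disc $D$, and a holomorphic map $\Phi:V\times D\to M_{e+\deg g}$ such that
\begin{enumerate}
\item $\Phi(x,0)=gx$;
\item $\delta_z(\Phi(x,\tau))=\delta_z(x)$ for $z\in S$;
\item $\Phi(x,\tau)\in M^\circ_{e+\deg g}$ for $\tau\neq0$.
\end{enumerate}
\end{Lem}

\begin{proof}
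Add to $S$ the base points of $x_0$, and one further point $z_0$ with $m_{z_0}=c+1$. Define $\mc{T}$ as in Lemma \ref{PROD}. By Serre duality, we can choose distinct $z_1,\ldots,z_l\notin S$ and nonzero $v_j\in T_{f(z_j)}X$ so that the principal parts $v_j/(t-z_j)$ span $H^1(\mc{T})$ and satisfy a relation with all coefficients nonzero. Since $X$ is rationally connected, there is a free curve through $f(z_j)$ with tangent vector $v_j$ \cite[IV.3.9]{Kol}. Let $b_j$ be its degree.

Consider the curves $C_\eta\subset\mb{P}^1\times(\mb{P}^1)^l$ given by $(t-z_j)s_j=\eta_j$. Attaching the free curves to $x_0$ gives a quasimap from the comb $C_0$. Let $Q$ be the germ at this point of the space of pairs consisting of $\eta$ and a quasimap from $C_\eta$ to $X$, up to scale. Put $g=\prod(t-z_j)^{b_j}$. Substituting $s_j=\eta_j/(t-z_j)$ and multiplying by $g$ defines a map $Q\to M_{e+\deg g}/\mb{C}^*$. It commutes with $\delta$, and it is smooth where all $\eta_j\neq0$.

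As in Lemma \ref{PROD}, obstructions for $\delta:Q\to\prod\mc{D}_z$ lie in the first cohomology of the corresponding bundle on $C_0$. This group is $H^1(\mc{T})$, because the teeth are free. Changing the lift of $\eta_j$ changes the obstruction by the class of $v_j/(t-z_j)$, as in \cite[Section 2]{GHS}. So $\delta$ is smooth, and we can write $Q=\prod\mc{D}_z\times\mb{C}^N$ as germs. The relation gives a vector $\xi\in\mb{C}^N$ with $d\eta_j(\xi)\neq0$ for all $j$.

The teeth deform along with their points of attachment, so we obtain $\sigma:V\to Q$ with $\eta\circ\sigma=0$ that lifts $x\mapsto gx$. Let $\Phi(x,\tau)$ be the image of $\sigma(x)+\tau\xi$, suitably scaled. Then (1) and (2) hold, and each $\eta_j$ is $\tau$ times a unit. So for $\tau\neq0$, the map $\delta$ is smooth on a neighborhood of $\Phi(x,\tau)$. At any point of this neighborhood, the jet of length $c+1$ at $z_0$ can be varied arbitrarily to first order with the other $\delta_z$ fixed. Such deformations preserve the base divisor, so they are deformations of the handle. The handle is therefore $c$-free, which proves (3).
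\end{proof}

\section{A Lefschetz theorem away from the bad locus}
Let $J_m(X)$ be the smooth variety of maps ${\rm Spec}\,\mb{C}[t]/t^m\to X$, where $m\geq1$.

\begin{Def}
A complex $G$ on $J_m(X)$ has \emph{length} $m$. It has \emph{level at least $a$} if it has depth at least $\dim J_m(X)+a$. For $z\in\mb{P}^1$ we define two complexes on $M_e$.
\begin{enumerate}
\item Pull $G$ back to $J_m(\wh X)$ and take its derived direct image in $(\mb{C}[t]/t^m)^{n+1}$. Let $A_z(G)$ be the pullback of the result by the jet of $x$ at $z$.
\item Let $E_z(G)$ be the derived direct image of $\ev_z^*G$ from the open set where $x(z)\neq0$.
\end{enumerate}
\end{Def}

The two agree where $x(z)\neq0$, and there is a natural map $A_z(G)\to E_z(G)$. The complex on jets in (1) is equivariant for the units of $\mb{C}[t]/t^m$. So $A_z(G)$ is locally pulled back from $\mc{D}_z$, and it is preserved by multiplication by a form $g$ with $g(z)\neq0$. For $E_z(G)$, multiplication by $g$ gives a base change map. On $M_e^\sharp$, this complex is also locally pulled back from $\mc{D}_z$, provided $m\leq c'$.

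\begin{Prop}\label{LEF}
Let $S\subset\mb{P}^1$ be finite, and let $G_z$, $z\in S$, have level at least $0$ and lengths $m_z$ with sum $m$. Let $K$ be $\bigotimes_{z\in S}A_z(G_z)$. If $S=\{z\}$ and $m=1$, we also allow $K=E_z(G_z)$. If $c\geq2i+10$ and $e\gg c+m$, then the pullback
\[
\bigotimes_{z\in S}H^*(J_{m_z}(\wh X),G_z)\to H^*(M_e^\circ,K)
\]
is an isomorphism in degrees at most $i$.
\end{Prop}

\begin{proof}
\emph{Step 1: the cohomology of $M_e$.} The first complex is the restriction of a complex on $H^0(\mc{O}(e))^{n+1}$ of depth at least $(n+1)(e+1)-m$. On its support, $m$ of the $de+1$ equations $F(x)=0$ already hold. By (D1), its restriction to $M_e\cup\{0\}$ has depth at least $re+n=\dim M_e$. By (D4) and (D2), the pullback to $H^*(M_e,K)$ is an isomorphism in degrees at most $i+1$.

The complex $E_z(G_z)$ has the same depth, by (D1). For it, the pullback is an isomorphism in all degrees, since $x(t)\mapsto x(\lambda t)$ retracts $\{x(z)\neq0\}$ onto $\wh X$ while fixing $x(z)$.

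In both cases $K$ lies in nonnegative degrees. Also, removing a closed set of codimension at least $c/2$ from an open subset of $M_e$ does not change its cohomology in degrees at most $i+3$.

\emph{Step 2: adding one base point.} Fix $z_0\notin S$, and identify $M_{e-1}$ with the locus $x(z_0)=0$ in $M_e$. Take $c'\gg c+m$ and $e\gg c'$. By Lemma \ref{SHARP}, the sets $M_e^\sharp$ and $M_e^\sharp\cap M_{e-1}$ have complements of codimension at least $c/2$ in $M_e^\circ$ and $M_{e-1}^\circ$. So restriction defines a map
\begin{equation}\label{stab}
H^j(M_e^\circ,K)\to H^j(M_{e-1}^\circ,K)\qquad(j\leq i+1).
\end{equation}
We show that it is an isomorphism.

Put $u=n+i+4$. Choose a set $W$ of $c+u+2i+8$ points of $\mb{P}^1\setminus(S\cup\{z_0\})$. For $I\subset W$, let $O_I\subset M_e^\sharp$ be the open set with no base point in $I$. The sets $O_I$ with $|W\setminus I|\leq c$ are closed under intersection. They cover all but a set of codimension greater than $c$, both in $M_e^\sharp$ and in $M_e^\sharp\cap M_{e-1}$. By Mayer--Vietoris, it suffices to compare each such $O=O_I$ with $O'=O\cap M_{e-1}$.

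Let $\pi:O\to X^I$ be evaluation. By Lemma \ref{PROD}, it is locally a projection from a product, and $K$ is pulled back from the other factor. Hence $R\pi_*K$ has depth at least $\dim X^I$. Let $L\subset X^I$ be a general complete intersection of dimension $i+3$, and put $N=\pi^{-1}(L)$. By (D3) and generic base change, $H^j(O,K)=H^j(N,K)$ for $j\leq i+1$. In the same way, $H^j(O',K)=H^j(N',K)$ for $N'=N\cap M_{e-1}$.

Let $a=\dim M_e-\codim L$, and let $\overline K$ be the derived direct image of $K|_N$ in $M_e$. It has depth at least $a$. Since $M_{e-1}$ is cut out by $n+1$ linear equations, (D4) gives
\[
H^j(N,K)=H^j(M_{e-1},\overline K)\qquad(j\leq i+1),
\]
and $\overline K|_{M_{e-1}}$ has depth at least $a-n-1$. On $M_e^\sharp$, the data $N$ and $K$ involve only the factors $\mc{D}_z$ with $z\in S\cup I$, while $M_{e-1}$ involves only $\mc{D}_{z_0}$. So there $\overline K|_{M_{e-1}}$ is the derived direct image of $K|_{N'}$. By (D2), it remains to prove
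\[
\dim(\overline N\setminus M_e^\sharp)\leq a-u.
\]
The set of codimension greater than $c'$ in Lemma \ref{SHARP} is small enough, so consider $\overline N\cap\Thin(\Delta)$. By properness, each of its points comes from a point of the graph space, with marked points over $I$, whose evaluation lies in $L$.

Suppose fewer than $u$ marked points lie on bubbles. Every pair of the others maps to $\Delta$. So the evaluation lies in a fixed closed subset of $X^I$ of codimension at least $\lfloor(|I|-u)/2\rfloor>i+3$, which a general $L$ avoids. Hence there are at least $u$ bubbles. That locus has dimension at most $\dim M_e-1-u$, and a general $L$ cuts it down by $\codim L$. Adding one for scaling gives the bound, so \eqref{stab} is an isomorphism.

\emph{Step 3: adding many base points.} By Steps 1 and 2, the groups $H^j_{\Bad_e}(M_e,K)$ for $j\leq i+1$ are independent of $e\gg c+m$. We must show that they vanish, and we may now take $e$ as large as we like.

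Let $g$ be a form with no zeros in $S$, and put $e'=e+\deg g$. The preimage of $\Bad_{e'}$ in $M_e$ contains $\Bad_e$. We claim that the difference has codimension at least $c/2$. The $(c+1)$st powers of the graphs of the handles in $\Bad_{e'}$ lie in a proper closed subset of $(\mb{P}^1\times X)^{c+1}$. Evaluating at $c$ general $(c+1)$-tuples shows that this imposes at least $c$ conditions on $c(c+1)$-free handles. By Lemma \ref{SHARP}, the other handles have codimension at least $c/2$ in $M_e^\circ$ when $e$ is large. This proves the claim.

Let $\mc{H}_e=\tau_{\leq i+1}R\Gamma_{\Bad_e}K$ be the truncated local cohomology complex. By the claim and (D2), restriction gives maps $g^*\mc{H}_{e'}\to\mc{H}_e$, compatible with products of forms. They induce isomorphisms on hypercohomology in degrees at most $i+1$.

Now take $g$ and $\Phi$ from Lemma \ref{GLUE}. By (2), there is a map $\Phi^*K\to{\rm pr}_V^*K$ extending the given one at $\tau=0$. By (3), $\Phi^{-1}(\Bad_{e'})=B\times\{0\}$ for a closed $B\subset V$. So on $V$, our map factors through the restriction to $V\times\{0\}$ of local cohomology along $B\times\{0\}\subset V\times D$. By the K\"unneth formula this restriction is zero, since $H^*_{\{0\}}(D)\to H^*(\{0\})$ is zero.

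Cover the compact space $M_e/\mb{C}^*$ by finitely many such $V$ and multiply the corresponding forms. For this product $g$, the map $g^*\mc{H}_{e'}\to\mc{H}_e$ vanishes on all cohomology sheaves. A composite of $i+2$ such maps is zero, as the complexes lie in degrees $0,\ldots,i+1$. This composite is also an isomorphism on hypercohomology in degrees at most $i+1$, so these groups vanish.
\end{proof}

\section{Forbidding finitely many base points}
Fix any $y\in X$, and write $Z^\sharp=Z_{e,y}\cap M_e^\sharp$.

\begin{Prop}\label{EQUI}
Let $e\gg c'\gg i\geq1$. For every $S\subset\mb{C}$ with $|S|\leq i$, the evaluation map
\[
\{x\in Z^\sharp:x(z)\neq0\text{ for all }z\in S\}\to\wh X^S
\]
is an isomorphism on cohomology in degrees at most $i$.
\end{Prop}

Proposition \ref{LEF} gives a K\"unneth formula for the complexes $A_z$, and we need one for the $E_z$. Their difference is built from complexes of the same kind at deeper base points, so we can use induction. Let $A_z(k,G)$ and $E_z(k,G)$ be the direct images of $A_z(G)$ and $E_z(G)$ under $t_z^k:M_{e-k}\to M_e$, restricted to $M_e^\sharp$. If $G$ has level at least $a$, both lie in degrees at least $a$.

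\begin{Lem}\label{FILT}
Suppose $G$ has length $m\leq c'$ and level at least $a$. The fiber of $A_z(k,G)\to E_z(k,G)$ is a finite iterated extension of complexes $E_z(k+u,G')$, where $u\geq1$ and $G'$ has length $m+3(d-1)u$ and level at least $a+2u$.
\end{Lem}

\begin{proof}
Partition $X$ into locally closed pieces, on each of which one ordering of the coordinates can be used to define $\delta_z$. Stratify $M_e^\sharp$ by the order $k+u$ of vanishing at $z$ and by the piece containing $f(z)$. Then $A=A_z(k,G)$ is an iterated extension of the complexes $R\iota_*\iota^!A$ over the strata. The strata with $u=0$ together give $E_z(k,G)$.

For $u\geq1$, apply $\delta_z$ to $x/t_z^k$. By uniqueness of Weierstrass factorization, it is defined on an analytic neighborhood of the whole stratum. It is locally a projection from a product, and both $A$ and the stratum are pulled back from $\mc{D}_z$. Hence $\iota^!A$ is pulled back from a complex on the jets of the handle of length $m'=m+3(d-1)u$.

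By Lemma \ref{PROD}, the map from the locus of order $k+u$ to $J_{m'}(X)$ is also locally a projection from a product. So $R\iota_*\iota^!A=E_z(k+u,G')$, where $G'$ is the derived direct image in $J_{m'}(X)$ of our complex on the image of the stratum. Finally, $\iota^!A$ has depth at least
\[
\dim M_{e-k}+a=\dim M_{e-k-u}+a+ru.
\]
Testing this at smooth points of the reduced fibers of the projection shows that $G'$ has level at least $a+ru$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{EQUI}]
Put $S'=S\cup\{\infty\}$, $i'=i+n+1$, $b=|S'|+3di'$, and $c=2b+10$. Consider data $(k_z,G_z)_{z\in S'}$, where the $G_z$ have lengths $m_z$ and their levels sum to at least $a$. We claim that if $\sum(m_z+k_z)+3dj\leq b$, then the cone of the cup product
\[
\bigotimes_zR\Gamma(M_e^\sharp,E_z(k_z,G_z))\to R\Gamma\Big(M_e^\sharp,\bigotimes_zE_z(k_z,G_z)\Big)
\]
lies in degrees at least $a+j$. This is clear for $j<0$, and we induct on $j$.

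For $j\geq0$, the same statement for the $A_z(k_z,G_z)$ follows from Proposition \ref{LEF}, applied on $M_{e-\sum k_z}$ and on each $M_{e-k_z}$. Indeed, $M_e^\sharp$ meets each of these spaces in a subset of its good locus $M^\circ$ whose complement has codimension at least $c/2$.

Now filter each $A_z$ by Lemma \ref{FILT}. Consider a term of the resulting filtration other than $\bigotimes E_z(k_z,G_z)$, and let $u\geq1$ be the total increase in the $k_z$. The sum $\sum(m_z+k_z)$ has grown by at most $3du$, and the level by at least $2u$. By the claim for $j-u$, the cone for this term lies in degrees at least $a+j+u$. The claim for $j$ follows from the exact triangles.

Apply the claim with $k_z=0$, $m_z=1$, and $j=i'$. Take $G_z=\Lambda$ for $z\in S$, and let $G_\infty$ be the skyscraper sheaf at $y$ placed in degree $n-1$. By Lemma \ref{PROD}, $\bigotimes E_z(G_z)$ is the derived direct image of its restriction to the locus with no base point in $S'$. Proposition \ref{LEF} computes the cohomology of each factor $E_z(G_z)$. We obtain the desired statement with an extra factor $\mb{C}^*$ on both sides, coming from the scale of $x(\infty)$, and this factor cancels.
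\end{proof}

\section{Removing all base points}
\begin{Prop}\label{LAST}
Let $e\gg c'\gg i\geq1$, and let $Z^+\subset Z^\sharp$ be the base point free locus. Then $Z^+\to\Omega^2_eX$ is an isomorphism on cohomology in degrees at most $i$.
\end{Prop}

\subsection{A model for the double loop space}
The affine variety $\mb{P}^n\setminus X$ has a handle decomposition with indices at most $n$ \cite{AF}. Taking a spine in a semialgebraic triangulation gives a compact semialgebraic $P\subset\mb{P}^n\setminus X$ of real dimension at most $n$ such that $X\to\mb{P}^n\setminus P$ is a homotopy equivalence. Let $\Sigma\subset\mb{C}^{n+1}$ be the cone over $P$. It has real codimension at least $n\geq4$, and it meets the cone over $X$ only at $0$.

Let $Y_l$ be the affine space of sections of $\mc{O}(e)^{n+1}$ of the form $x(t,\bar t)/(1+|t|^2)^l$, with $x$ of bidegree $(e+l,l)$, that take the value $\wh y$ at $\infty$. It contains $Z_{e,y}$, and its evaluation at any $l$ points of $\mb{C}$ is surjective. Let $Y_l^+$ consist of the sections avoiding $\Sigma$. By Stone--Weierstrass, the homology of $Y_l^+$ converges to that of the space of all based continuous sections avoiding $\Sigma$. That space is equivalent to $\Omega^2_eX$, since $\Omega^2\mb{C}^*$ is contractible. So it suffices to compare $Z^+$ with $Y_l^+$ for all large $l$.

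\subsection{A truncated resolution}
Put $b=2i+4$ and assume $l\geq3b$. Let $Y$ be $Y_l$ or $Z^\sharp$, and let $j:Y^+\to Y$ be the open set just considered. Call $z$ a \emph{bad point} of $x\in Y$ if $x(z)\in\Sigma$. On $Z^\sharp$, the bad points are the base points.

Consider the space of pairs consisting of $x\in Y$ and a probability measure supported on at most $b$ bad points of $x$. Let $p$ be its projection to $Y$, which is proper. Let $\mc{K}$ be the fiber of $\Lambda\to Rp_*\Lambda$, and let $\mc{R}$ be the cone of $j_!\Lambda\to\mc{K}$. We obtain a triangle
\[
\RHom(\mc{R},\Lambda)\to\RHom(\mc{K},\Lambda)\to R\Gamma(Y^+,\Lambda),
\]
compatible with restriction from $Y_l$ to $Z^\sharp$. Proposition \ref{LAST} follows from the next two lemmas.

\begin{Lem}
Restriction from $Y_l$ to $Z^\sharp$ is an isomorphism on the cohomology of $\RHom(\mc{K},\Lambda)$ in degrees less than $2b$.
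\end{Lem}

\begin{proof}
Filter by the size $k$ of the support of the measure. The graded pieces of $\RHom(\mc{K},\Lambda)$ are
\[
R\Gamma_{B_k}(Y\times\Conf_k(\mb{C}),{\rm sgn})[3k],\qquad0\leq k\leq b,
\]
where $B_k$ consists of the pairs $(x,S)$ such that every point of $S$ is bad for $x$. Ignore the shift and push forward to $\Conf_k(\mb{C})$. The costalk at $S$ is the relative cohomology of the pair $(Y,\bigcup_{z\in S}Y_z)$ with degrees raised by $2k$, where $Y_z$ is the open set on which $z$ is not bad.

For $Y=Y_l$, the intersection of the $Y_z$ over a subset $S_0\subset S$ is equivalent to $\wh X^{S_0}$. Apply Proposition \ref{EQUI} with $5b$ in place of $i$, together with Mayer--Vietoris. We find that the fiber of the restriction map has costalks in degrees greater than $5b+2k$. A constructible complex on a manifold of real dimension $2k$ with this property lies in degrees greater than $5b$. Shifting by $3k\leq3b$ gives the lemma.
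\end{proof}

\begin{Lem}
For both choices of $Y$, the complex $\RHom(\mc{R},\Lambda)$ lies in degrees at least $b/2$.
\end{Lem}

\begin{proof}
If $x$ has $k<\infty$ bad points, the fiber of $p$ is the $(b-1)$-skeleton of a simplex with $k$ vertices. So the stalk of $\mc{R}$ vanishes for $k\leq b$, and is concentrated in degree $b$ for $k>b$. If there are infinitely many bad points, the stalk lies in degrees at most $3b$.

In $Y_l$, having at least $k$ bad points is a condition of real codimension at least $2\min(k,l)$. So every stratum contributes in degrees at least $b$.

On $Z^\sharp$, stratify by the multiplicities of the base points. On each stratum $\iota:T\to Z^\sharp$, the complex $\mc{R}$ becomes constant once the base points are ordered. By Hochschild--Serre we may pass to this finite cover. It then suffices to show that $R\Gamma(T,\iota^!\Lambda)$ lies in degrees at least $3k/2$, where $k>b$ is the number of base points. If $r\geq3$, this follows from (D2), since $T$ has codimension at least $2k$.

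Now let $r=2$. Call a base point $z$ \emph{ordinary} if it is simple and $f(z)\in X^\circ$. We first describe the factor $\mc{D}_z$ at such a point, by looking at the quasimap $t_zf$. The graph space has $d!$ points over it, one for each line through $f(z)$. At each of them the graph space is smooth, and its boundary is a smooth divisor mapping isomorphically to the base point locus. So the space of quasimaps is locally homeomorphic to $d!$ manifolds glued along a common smooth divisor. Its local cohomology $\omega$ along the divisor is locally constant and lies in degrees $1$ and $2$. In degree $1$, it is the pullback of the local system $\rho=\Lambda^{d!}/\Lambda$ on $X^\circ$ defined by $U$.

If $f$ has $2$-transitive monodromy, then $f^*\rho$ has no invariants. Indeed, an invariant is a function on the sheets that each group element changes by a constant. This constant is zero on point stabilizers, and these generate the group. So the function is constant.

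Refine the stratification so that $T$ has exactly $k'$ ordinary base points. Enlarge $T$ to the set of all quasimaps in $Z_{e,y}\setminus\Thin(\Delta)$ of the same type that satisfy Lemma \ref{SHARP}(1). This adds a set of codimension greater than $c'-n$ in $Z_{e,y}$, so by (D2) it changes the contribution of $T$ only in degrees above $b$. Dividing out the ordinary base points gives a map $\varpi:T\to T'$, where $T'$ is a stratum of $Z_{e-k',y}$ with its base points ordered. Each base point that is not ordinary imposes at least two conditions, so $T'$ has codimension at least $2(k-k')$.

The fiber of $\varpi$ over $x'$ is the space ${\rm PConf}_{k'}(C)$ of ordered configurations in a dense open subset $C$ of $f^{-1}(X^\circ)$. By Lemma \ref{PROD} and the K\"unneth formula, the costalk of $R\varpi_*\iota^!\Lambda$ at $x'$ is
\[
\big(\text{costalk of }\Lambda_{Z_{e-k',y}}\text{ at }x'\big)\otimes R\Gamma({\rm PConf}_{k'}(C),\omega^{\boxtimes k'}).
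\]
The second factor lies in degrees at least $3k'/2$. To see this, use the Leray spectral sequence of ${\rm PConf}_{k'}(C)\subset C^{k'}$, whose terms are indexed by partitions of the $k'$ points \cite{Tot}. A block of size $s\geq2$ contributes at least $s$ from the factors $\omega$, and $s-1$ from the local configuration space. A block of size $1$ contributes at least $2$, because $H^0(C,f^*\rho)=0$.

So $R\varpi_*\iota^!\Lambda$ has depth at least $\dim Z_{e-k',y}+3k'/2$. By (D2), its cohomology lies in degrees at least $2(k-k')+3k'/2\geq3k/2$.
\end{proof}

\subsection{Completion of the proofs}
\begin{proof}[Proof of Theorem \ref{FREE}]
Take $e\gg c'\gg\mu$. Proposition \ref{LAST} holds for every field $\Lambda$, and the spaces involved have finitely generated homology in each degree. So $Z^+\to\Omega^2_eX$ is an isomorphism on integral homology in degrees at most $\mu$.

The set $Z^+$ is open in the manifold $\Mor^\mu_{e,y}$. Evaluation at $\mu$ further points is smooth on this manifold. So by Lemma \ref{SHARP}(2), the complement of $Z^+$ has complex codimension at least $\lfloor\mu/2\rfloor$. Hence $\Mor^\mu_{e,y}\to\Omega^2_eX$ is an isomorphism on homology in degrees at most $\mu-3$.

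For the unbased statement, evaluate at $\infty$. This is a submersion on $\Mor^\mu_e$ and a fiber bundle on $\Map_e(S^2,X)$. In both cases the costalks of the direct image of $\Lambda$ on $X$ are the cohomology groups of the fibers, with degrees raised by $\dim_{\mb{R}}X$. The based statement then shows that the relative cohomology of the pair vanishes in degrees at most $\mu-3$, for every $\Lambda$. This gives the isomorphism on $H_i(-;\mb{Z})$ for $i\leq\mu-4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN}]
Put $\mu=i+4$. Lines through $y$ are free, and $T_X$ has a trivial summand on each of them. So $\Mor^\mu_{e,y}$ is an open subset of the manifold $\Mor'_{e,y}$. Since $y$ is very general, every component of $\Mor_e\setminus\Mor_e^\mu$ that meets $\Mor_{e,y}$ sweeps out $X$. By Proposition \ref{JUMP}, for $e\gg\mu$ such a component consists of covers of lines or has codimension greater than $\mu+n$. Thus $\Mor'_{e,y}\setminus\Mor^\mu_{e,y}$ has codimension greater than $\mu$, and the result follows from Theorem \ref{FREE}.
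\end{proof}

\end{document}
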